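\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\title[Modularity lifting at every prime]{Modularity lifting for Hilbert modular forms at every prime, with no hypothesis on residual image or parity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qpbar}{\overline{\Q}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\rhobar}{\overline{\rho}}
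\newcommand{\rbar}{\overline{r}}
\newcommand{\eps}{\varepsilon}

\newtheorem*{thmn}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}
\begin{abstract}
We prove a modularity lifting theorem for potentially Barsotti--Tate (and more generally potentially diagonalizable) representations over arbitrary totally real fields. It holds for every prime, including $2$, and assumes nothing about the residual image or about complex conjugation. Without assuming residual modularity, we show that every such irreducible representation is totally odd and potentially modular.
\end{abstract}
\maketitle

\section{Introduction}
Kisin \cite{Kis} proved modularity lifting theorems for potentially Barsotti--Tate representations $\rho$ by finding the components of local deformation rings, and Gee \cite{Gee} extended them to arbitrary totally real fields $F$. As corrected by its erratum, Gee's theorem needs three things besides the modularity of $\rhobar$. The prime $p$ must be odd; $\rhobar|_{G_{F(\zeta_p)}}$ must be absolutely irreducible (with a further condition if $p=5$); and $\rhobar$ must have a modular lift which is potentially ordinary wherever $\rho$ is. We remove all three, together with the hypothesis on the determinant. Here $\rhobar$ denotes the semisimplified reduction.

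\begin{thmn}
Let $p$ be any prime, $F$ any totally real field, and $\rho:G_F\to\GL_2(\Qpbar)$ a continuous irreducible representation ramified at only finitely many places. Assume that
\begin{enumerate}
\item for each $v|p$, $\rho|_{G_{F_v}}$ is de Rham with distinct labelled Hodge--Tate weights, and either these differ by one at every embedding of $F_v$, or $\rho|_{G_{F_v}}$ is potentially diagonalizable.
\end{enumerate}
Then $\rho$ is totally odd, and becomes modular over a finite totally real extension of $F$. If in addition
\begin{enumerate}
\item[(2)] $\rhobar$ is modular, or has solvable image,
\end{enumerate}
then $\rho$ is modular.
\end{thmn}

Potential diagonalizability is meant in the sense of \cite{BLGGT}. Condition (1) holds for all potentially Barsotti--Tate representations and all ordinary ones of regular weight, and the type may vary with $v$. In (2), $\rhobar$ may be reducible or dihedral. For $p=2$ it may be trivial, and in that characteristic the modularity of $\rhobar$ says nothing about the parity of $\rho$.

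The closest earlier results are as follows. For $p>2$, the matching of ordinary places and the condition at $5$ were removed by Barnet-Lamb--Gee--Geraghty \cite{BLGG} and Khare--Thorne \cite{KT}, who keep the irreducibility of $\rhobar|_{G_{F(\zeta_p)}}$. Some residually dihedral cases are treated in \cite{Th16}, and residually reducible cases by Skinner--Wiles \cite{SW}, Pan \cite{Pan} and Dotto--Thorne \cite{DT}. For $p=2$ and totally odd $\rho$, there are the theorems of \cite{Kis2} and \cite{Th17} for non-solvable $\rhobar$, and of \cite{All} in the ordinary dihedral case; the preprint \cite{OAI} treats odd representations of $G_\Q$. Recently Thorne \cite{Th26} proved potential modularity for every $p$ and $\rhobar$, provided that $\rho$ is totally odd, potentially Barsotti--Tate, and ordinary at all $v|p$. Calegari \cite{Cal} proved oddness under hypotheses on $p$ and $\rhobar$.

The theorem stops short of the Fontaine--Mazur--Langlands conjecture in regular weight in two ways. We do not prove Serre's conjecture over $F$, which is what is needed to drop (2). We also do not treat representations of higher weight which fail (1); see \cite{Die} for some of those.

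The main step, Theorem \ref{unitary}, is an automorphy lifting theorem for unitary groups with no hypothesis on the residual image. After a solvable base change, two congruent representations can be joined by a family which is a Galois representation modulo $p^N$, for any given $N$. Taylor--Wiles primes allow us to improve this to arbitrary precision, with losses that do not depend on the base change, and automorphy then spreads along the family. We apply this to $\ad^0\rho$. In odd dimension the real places impose no condition, which is why $p=2$ and even representations need no separate treatment.

Several of the ideas are borrowed. Patching at a point of characteristic zero with pseudodeformation rings comes from \cite{Pan} and Newton--Thorne \cite{NT}. The use of constants which are uniform in the number field is the theme of \cite{Th26}. Our successive approximation is modelled on the relative deformation theory of \cite{FKP}. We also use Harris's tensor product trick as in \cite{BLGGT}, Calegari's approach to parity through the symmetric square, and Qian's version \cite{Qian} of the Dwork family.

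\section{Connected families}\label{families}
Let $E/\Q_p$ be a finite extension, which we enlarge freely, with integers $\cO$ and uniformiser $\varpi$. Let $\eps$ be the cyclotomic character. Until section \ref{final}, $L$ is a CM field with maximal totally real subfield $F$ and complex conjugation $c$, and $n$ is odd.

We call $r:G_L\to\GL_n(\Qpbar)$ \emph{polarised} if it is continuous and finitely ramified, and $r^c\cong r^\vee$. It is \emph{automorphic} if $r\otimes\eps^{(1-n)/2}$ is attached to a regular algebraic, conjugate self-dual, cuspidal representation $\pi$ of $\GL_n(\mathbb{A}_L)$; we then write $r=r_\pi$. We use local--global compatibility at all finite places (\cite[Theorem 2.1.1]{BLGGT}, \cite{Car}) without comment.

A \emph{base change} replaces $F$ by a totally real solvable extension $F'$, and $L$ by $F'L$. By \cite[Lemma 4.1.2]{CHT} we may prescribe finitely many completions of $F'$ and make it linearly disjoint from any finite extension. We may therefore also make it disjoint from any $p$-adic Lie extension, since a compact $p$-adic Lie group has open Frattini subgroup. Base change does not affect the automorphy of a representation which stays irreducible \cite[Lemma 1.4]{BLGHT}.

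Let $K/\Q_l$ be finite. Two representations of $G_K$ are \emph{linked} if, after a finite extension of $K$, they are isomorphic to the specialisations at two $\cO$-points of some $G_K\to\GL_n(C)$, where $C$ is a complete local Noetherian $\cO$-algebra whose rigid generic fibre is smooth and connected. If $l=p$, we ask that all the $\Qpbar$-specialisations be semistable with the same labelled weights. Tensor products of linked pairs are linked. Two points on one component of a crystalline lifting ring are linked, because that ring is regular after inverting $p$ (see \cite[\S1.4]{BLGGT} and \cite[Theorem 2.3.1]{Con}).

A pair $(r_0,r_1)$ of polarised representations is \emph{good} if:
\begin{enumerate}
\item[(a)] their semisimplified reductions are isomorphic;
\item[(b)] each $r_i(G_{L(\zeta_{p^\infty})})$ is irreducible, and its regular semisimple elements are dense in it;
\item[(c)] some $\sigma\in G_L$ has $r_0(\sigma)=r_1(\sigma)=1$ and $\eps(\sigma)$ of infinite order;
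\item[(d)] $r_0$ and $r_1$ are linked at every finite place.
\end{enumerate}
Let $\cG=\GL_n\rtimes\{1,\jmath\}$, where $\jmath g\jmath={}^tg^{-1}$. Extending $r$ to a homomorphism $G_F\to\cG$ amounts to giving a perfect symmetric pairing with $\langle r(g)x,r(cgc)y\rangle=\langle x,y\rangle$. An element $g\jmath$ is an involution exactly when $g$ is symmetric. Since symmetric matrices lift, \emph{lifting a $\cG$-valued homomorphism is never obstructed at a real place}, even if $p=2$.

\begin{prop}\label{family}
Let $(r_0,r_1)$ be good. After a base change preserving this property, $L/F$ is unramified at all finite places, the $r_i$ extend to $G_{F,S}\to\cG(\cO)$ for a finite set $S$ of split places properly containing those above $p$, and the following holds.

There are an $\cO$-flat complete local Noetherian domain $B$, points $x_0,x_1:B\to\cO$, and integers $e,q\geq1$ with this property. Put $J=\ker x_0\cap\ker x_1$. For every large $k$ there are a set $Q_k$ of $q$ split places outside $S$ and a homomorphism
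$$R_k:G_{F,S\cup Q_k}\to\cG(B/p^kJ)$$
such that:
\begin{enumerate}
\item $x_i\circ R_k=r_i$ for $i=0,1$.
\item For $v|p$, $R_k|_{G_{F_v}}$ lifts to a representation over $B$ whose $\Qpbar$-specialisations are semistable with the weights of $r_0$.
\item For $v\in Q_k$ we have $q_v\equiv1\bmod p^k$, inertia at $v$ acts trivially modulo $p^{e+2}$, and the characteristic polynomial of any Frobenius lift has discriminant dividing $p^e$.
\end{enumerate}
\end{prop}

The proof takes up the rest of this section. Let $K_0/F$ be the extension cut out by $L,r_0,r_1,\eps$. All base changes will be disjoint from it, so (b) and (c) persist. A first base change gives $L/F$ and $S$ as in the statement, and for each $v\in S$ a linking family $R_v:G_{F_v}\to\GL_n(C_v)$.

\begin{lemma}\label{lattice}
After conjugation, $r_0$ and $r_1$ extend to homomorphisms $G_F\to\cG(\cO)$ with the same reduction $\rbar$.
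\end{lemma}
\begin{proof}
By Schur's lemma the pairing attached to $r_i$ is symmetric or alternating, and it is symmetric because $n$ is odd. We work over $\overline{\Z}_p$. If $\mathcal{L}$ is a stable lattice with dual $\mathcal{L}^*$, then their midpoint $\sum_{a\in\Qpbar^\times}(a\mathcal{L}\cap a^{-1}\mathcal{L}^*)$ is stable and self-dual. Let $V$ be its reduction.

Suppose that $W\subset V$ is an irreducible isotropic submodule. Lift a basis adapted to $W\subset W^\perp\subset V$, and scale its three parts by $a^{-1},1,a$, where $a$ has small positive valuation. The new lattice is stable and self-dual. Its reduction is the orthogonal sum of $W^\perp/W$ and the hyperbolic module $W\oplus V/W^\perp$.

Repeating this, we reach a sum of such hyperbolic modules and a module with no nonzero isotropic submodule. The latter is an orthogonal sum of irreducibles. These are pairwise non-isomorphic, as otherwise the graph of a suitably scaled isomorphism would be isotropic. The resulting module with pairing is thus determined by its Jordan--H\"older factors, and we conclude by (a).
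\end{proof}

Let $A=\cO[[t]]$, with maximal ideal $\m$ and points $t=0,\varpi$, and let $I=(t(t-\varpi))$. Then $(r_0,r_1)$ is a homomorphism $G_F\to\cG(A/I)$.

\begin{lemma}\label{approx}
There are a totally real abelian extension $F_\infty/F$ disjoint from $K_0$, finite subextensions $F_1\subset F_2\subset\cdots$, and compatible lifts $R^{(i)}:G_{F_i}\to\cG(A/\m^iI)$ of $(r_0,r_1)$. Moreover, some $\sigma\in G_{F_\infty L}$ satisfies $\eps(\sigma)\neq1$ and $R^{(i)}(\sigma)=1$ for all $i$.
\end{lemma}
\begin{proof}
Let $W=\ad\rbar$, and let $u\notin S$ split completely in the field cut out by $\rbar$ and $\zeta_p$. The map $H^1(F,W)\to H^1(F_u,W)$ is onto \cite[Theorem 9.2.3]{NSW}. So if $\tau$ lifts a generator of tame inertia at $u$, there are finitely many cocycles $\phi_j:G_F\to W$ whose values at $\tau$ span $W$. Replace the element $\sigma$ of (c) by $\sigma^p\tau$. It still satisfies (c), and now the $\phi_j(\sigma)$ span $W$. Let $K_1/K_0$ be cut out by the $\phi_j$.

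Let $F_\infty$ be the compositum of $F$ and the fields $\Q(\zeta_l)^+$, for $l$ unramified in $K_1/\Q$. It is disjoint from $K_1$, so after multiplying $\sigma$ by an element of $G_{K_1}$ we may assume that $\sigma$ fixes $F_\infty$. Every prime $l_0$ has local degree divisible by $p^\infty$ in $F_\infty$: take for $l$ a primitive prime divisor of $l_0^{p^m}-1$. Hence $F_\infty L$ has $p$-cohomological dimension at most one.

Suppose that $R^{(i)}$ is given. The obstruction to lifting it lies in $H^2(F_i,W')$, where $W'=W\otimes\m^iI/\m^{i+1}I$, and it vanishes at the real places. Let $W''$ be the kernel of $\Ind_{F_iL}^{F_i}W'\to W'$. Since $H^3(F_i,W'')$ is the sum of the groups $H^3(\mathbb{R},W'')$, the obstruction is a corestriction from $H^2(F_iL,W')$. It therefore dies over some finite $F_{i+1}\subset F_\infty$. Finally, we adjust the resulting lift by the $\phi_j$ to make it trivial on $\sigma$.
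\end{proof}

We now construct $B$ and $e$. Let $R:G_{F_\infty}\to\cG(A)$ be the limit of the $R^{(i)}$. By (b) there are $g_1,\dots,g_s\in G_{F_\infty L(\zeta_{p^\infty})}$ whose images under each $r_i$ are regular semisimple and span $M_n(E)$. For $v\in S$, choose $\gamma_v\in M_n(A)$ whose two specialisations conjugate those of $R_v$ to $r_0|_{G_{F_v}}$ and $r_1|_{G_{F_v}}$; this is possible since the conjugating matrices may be scaled. We can then find $f\in A$, nonzero at both points, which is divisible by each $\det\gamma_v$ and by the discriminant of each $R(g_j)$, and which satisfies
\begin{equation}\label{span}
fM_n(A)\subset\textstyle\sum_jA\,R(g_j).
\end{equation}

Let $B_0$ be the completed tensor product of $A$ and the $C_v$, with its two points $x_0,x_1$, and let $b_1,\dots,b_d$ generate its maximal ideal. Its generic fibre is smooth and connected, hence so is the locus $f\neq0$ \cite[Lemma 2.2.3]{Con}. This locus is the increasing admissible union of the generic fibres of the rings
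$$B_a=B_0[[y_1,\dots,y_d,w]]/(py_1-b_1^a,\dots,py_d-b_d^a,\ fw-p^a).$$
For large $a$, one connected component of the generic fibre of $B_a$ contains both points. Let $B$ be the image of $B_a$ in the functions on that component. It is an $\cO$-flat domain, $f$ divides $p^a$ in it, and a power of $\m_{B_0}$ maps into $pB$. Fix $e\geq1$ such that both $f$ and $\eps(\sigma)-1$ divide $p^e$ in $B$. Put
$$h=5e+1,\qquad N=10e.$$

Only now do we choose the field. For large $i$, $R^{(i)}$ gives $\widetilde R:G_{F_i}\to\cG(B/p^NJ)$, which has finite image modulo $p^N$. Outside $S$ it ramifies at finitely many places, each with finite inertial image. On a small open subgroup of $G_{F_v}$, the representation $\gamma_vR_v\gamma_v^{-1}$ takes values in $1+p^NM_n(B)$.

Make a base change from $F_i$, disjoint from the field cut out by $R^{(i)}$ and $\eps$, which kills the ramification outside $S$. Arrange also that the decomposition groups above $S$ lie in these small subgroups and in the kernel of $\widetilde R\bmod p^N$. Rename the new field $F$, and replace $\sigma$ and the $g_j$ by elements of $G_F$ with the same images under $R^{(i)}$ and $\eps$.

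For every $v$ in the new set $S$ we now have $R_v:G_{F_v}\to1+p^NM_n(B)$ which specialises exactly to $r_0$ and $r_1$. (To move between places conjugate under $g$, conjugate by a lift of $(r_0,r_1)(g)$.) Since $p^NB\cap J=p^NJ$,
\begin{equation}\label{local}
\widetilde R|_{G_{F_v}}\equiv R_v\bmod p^NJ\qquad(v\in S).
\end{equation}
Let $X=M_n(J/p^hJ)$, with the adjoint action of $\widetilde R$. It is an inverse limit of finite $G_{F,S}$-modules, so Poitou--Tate duality applies to it and its discrete dual $X^*=\Hom_{\mathrm{cts}}(X,\mu_{p^\infty})$.

\begin{lemma}\label{TW}
There is a $q$ such that for every $k$ there is a set $Q$ of $q$ split places outside $S$ with the following properties. For $v\in Q$ we have $q_v\equiv1\bmod p^k$, and $\widetilde R(\mathrm{Frob}_v)$ is conjugate modulo $p^N$ to some $\widetilde R(g_j)$. The classes in $H^1(G_{F,S\cup Q},X^*)$ which vanish at every $v\in Q$ are killed by $p^{2e}$.
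\end{lemma}
\begin{proof}
Let $K/F$ be the finite extension cut out by $\widetilde R\bmod p^N$ and $\zeta_{p^N}$. Let $K'$ be its maximal abelian extension of exponent $p^h$ unramified outside $S$, which is finite. Let $Y$ be the image of $G_{K(\zeta_{p^\infty})}$ in $\Gal(K'/K)$. For each $y\in Y$ and each $j$, choose a place whose Frobenius is $yg_j$ on $K'$ and is trivial on $\zeta_{p^k}$. This gives $q=s|Y|$ places.

A class vanishing at $Q$ is unramified there, so it is given by a cocycle $\phi$ on $\Gal(K'/F)$. For $y\in Y$ we have $\phi(y)=\phi(yg_j)-\phi(g_j)\in(g_j-1)X^*$. So $\phi(y)$ vanishes on $X^{g_j}$, which contains $\widetilde R(g_j)\cdot J/p^hJ$. By (\ref{span}), $p^e\phi(y)=0$. Thus $p^e\phi$ is inflated from $\Gal(K(\zeta_{p^\infty})/F)$. In this group $\sigma$ is central and acts on $X^*$ by $\eps(\sigma)$. Its cohomology is therefore killed by $\eps(\sigma)-1$, and so by $p^e$.
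\end{proof}

\begin{proof}[End of the proof of Proposition \ref{family}]
Fix $k\geq N$, and let $Q$ be given by Lemma \ref{TW} for $k+h$. For $N\leq m\leq k$, a \emph{solution of level $m$} is a homomorphism $G_{F,S\cup Q}\to\cG(B/p^mJ)$ such that:
\begin{itemize}
\item it agrees with $\widetilde R$ modulo $p^{6e}J$ (so it is tame at $Q$);
\item at $v\in S$ it is conjugate to $R_v$;
\item at $v\in Q$ the images of Frobenius and of a tame generator lift to commuting matrices $\Phi,T\in\GL_n(B)$ with $T\equiv1\bmod pJ$.
\end{itemize}
By (\ref{local}), $\widetilde R$ is a solution of level $N$, and a solution of level $k$ proves the proposition. We pass from level $m<k$ to level $m+1$ in three steps. For $m'\geq6e$ the kernel of $\cG(B/p^{m'+h}J)\to\cG(B/p^{m'}J)$ is $X$, and lowering $m'$ by $2e$ induces multiplication by $p^{2e}$ on $X$.

First, the solution lifts locally to $B/p^{m+h}J$ at all places in $S\cup Q$ and at infinity; at $Q$ this is because $T^{q_v}\equiv T\bmod p^{k+h}J$. The obstruction to a global lift is therefore locally trivial, and by duality and Lemma \ref{TW} it is killed by $p^{2e}$. So the reduction of our solution modulo $p^{m-2e}J$ lifts to $B/p^{m-2e+h}J$.

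Second, at $v\in S$ this lift differs from a conjugate of $R_v$ by a class in $H^1(F_v,X)$. By duality and Lemma \ref{TW} again, $p^{2e}$ kills the cokernel of
$$H^1(G_{F,S\cup Q},X)\to\textstyle\bigoplus_{v\in S}H^1(F_v,X).$$
Reduce modulo $p^{m-4e+h}J=p^{m+e+1}J$ and twist by a global cocycle. We get a homomorphism which is conjugate to $R_v$ at each $v\in S$, and which is unchanged modulo $p^{m-4e}J$. Note that $m-4e\geq6e$.

Third, at $v\in Q$ choose any lifts $\Phi$ and $T=1+Z$ to $\GL_n(B)$. The tame relation gives $[\Phi,Z]\equiv0\bmod p^{m+e+1}J$. Let $H(x)=\prod_{a\neq b}(x-\alpha_a+\alpha_b)\in B[x]$, where the $\alpha_a$ are the eigenvalues of $\Phi$. Up to sign $H(0)$ is the discriminant of $\Phi$. This is congruent modulo $p^{6e}$ to a divisor of $p^e$, so it divides $p^e$. The matrix
\begin{equation}\label{proj}
Z'=H(0)^{-1}H([\Phi,\cdot\,])Z
\end{equation}
commutes with $\Phi$ and is congruent to $Z$ modulo $p^{m+1}J$. Reduction modulo $p^{m+1}J$ therefore gives a solution of level $m+1$.
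\end{proof}

\section{Patching}
\begin{thm}\label{unitary}
Let $p$ be any prime and let $n$ be odd. If $(r_0,r_1)$ is good and $r_0$ is automorphic, then $r_1$ is automorphic.
\end{thm}

We prove this in the rest of the section, in the situation of Proposition \ref{family}. We first recall what we need from \cite[\S2 and Theorem A]{NT}, where $p$ is arbitrary. Fix an interval containing the weights of $r_0$. For a finite set $Q$, let $P_Q$ be the ring of conjugate self-dual pseudodeformations of $\rbar|_{G_L}$ which are unramified outside $S\cup Q$, and semistable above $p$ with weights in this interval. Let $\fq_Q\subset P_Q$ be the prime given by $r_0$. Let $\mathrm{Sel}_{Q,m}\subset H^1(G_{F,S\cup Q},\ad r_0/p^m)$ be cut out by the corresponding conditions above $p$.
\begin{enumerate}
\item[(P1)] The number of generators of $P_Q$ is bounded in terms of $|Q|$.
\item[(P2)] The kernel and cokernel of $\mathrm{Sel}_{Q,m}\to\Hom(\fq_Q/\fq_Q^2,\cO/p^m)$ are killed by a power of $p$ independent of $Q$ and $m$.
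\item[(P3)] If $r_0$ is automorphic and $r_0(G_{L(\zeta_{p^\infty})})$ is enormous, then $\fq_\emptyset/\fq_\emptyset^2$ is finite.
\end{enumerate}
A group is enormous if its regular semisimple elements span the matrix algebra, so (P3) applies by (b). By Proposition \ref{family}(2), $R_k$ gives a map $P_{Q_k}\to B/\m_B^k$.

\begin{lemma}\label{tangent}
There is an $a$ such that for all $m\leq k$, the $\cO$-module $p^a(\fq_{Q_k}/\fq_{Q_k}^2\otimes\cO/p^m)$ is generated by $nq$ elements.
\end{lemma}
\begin{proof}
By (P2) and (P3), $\mathrm{Sel}_{\emptyset,m}$ has bounded exponent. Restriction to inertia embeds $\mathrm{Sel}_{Q_k,m}/\mathrm{Sel}_{\emptyset,m}$ in $\bigoplus_{v\in Q_k}(\ad r_0/p^m)^{\mathrm{Frob}_v}$. By (\ref{proj}), $p^e$ times the $v$-th summand lifts to the centraliser of $r_0(\mathrm{Frob}_v)$, which is free of rank $n$. Now use (P2).
\end{proof}

Let $G/F$ be the definite unitary group in $n$ variables which is quasi-split at all finite places. By \cite{Lab}, $r_0$ comes from $G$. We may take the level to be Iwahori above $p$, hyperspecial outside $S$, and so small at the other places of $S$ that all arithmetic stabilisers are trivial.

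For $v\in Q=Q_k$, let $\Delta_v$ be the maximal $p$-quotient of $(k_v^\times)^n$, viewed as a quotient of the Iwahori subgroup. Let $M_Q$ be the module of $\cO$-valued forms on $G$ of the weight of $r_0$, whose level at $v\in Q$ is the kernel of this quotient, localised at $\rbar$. Let $M_Q^0$ be the same with Iwahori level at $Q$. Then $P_Q$ acts on $M_Q$ \cite[\S4]{NT}. The module $M_Q$ is free over $\cO[\prod_v\Delta_v]$, the trace identifies its coinvariants with $M_Q^0$, and the trace $M_Q^0\to M_\emptyset$ is onto.

At $v\in Q$ fix a Frobenius lift $\varphi_v$ and a tame generator $\tau_v$. On $M_Q$ we have the corresponding diamond operators $t_{v,a}$ and Bernstein operators $X_{v,a}$ $(1\leq a\leq n)$. We also have the double coset operators $T_w$ of the simple transpositions $w$ in the copy of $S_n$ at $v$. All of these commute with $P_Q$. We use the following standard facts (cf.\ \cite[\S2.2]{ACC}).
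\begin{enumerate}
\item[(H1)] The $t_{v,a}$ and $X_{v,a}$ commute. The characteristic polynomial of $\varphi_v^i\tau_v^j$ over $P_Q$ acts as $\prod_a(x-X_{v,a}^it_{v,a}^j)$.
\item[(H2)] The $T_w$ satisfy the braid relations and $T_w^2=q_v+T_w\nu_w$. Here $\nu_w\in\cO[\Delta_v]$ is a multiple of the sum of the elements of a cyclic subgroup of order at least $p^k$.
\end{enumerate}
In $P_Q$, let $\delta_v$ be the discriminant of $\varphi_v$, and let $s_{v,1},\dots,s_{v,n}$ be the non-leading coefficients of the characteristic polynomial of $\tau_v-1$. Put
$$b_{v,i}=\operatorname{tr}(\varphi_v^i\tau_v)-\operatorname{tr}(\varphi_v^i)\qquad(0\leq i<n).$$
Let $\fa$ be the ideal generated by all the $s_{v,i}$, and $\fb$ that generated by all the $b_{v,i}$. Put
$$\overline M_k=M_Q\Big/\Bigl(p^kM_Q+\sum_w(T_w-1)M_Q\Bigr),$$
where $w$ runs over the simple transpositions at all $v\in Q$. We have no control over $q$, so it matters that the next lemma involves each $\delta_v$ separately, rather than their product.

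\begin{lemma}\label{old}
The trace induces a surjection $\overline M_k\to M_\emptyset/p^k$. Its kernel $\mathcal{K}$ satisfies $2\mathcal{K}\subset\sum_{v\in Q}\mathcal{K}_v$ for submodules $\mathcal{K}_v$ with $\delta_v\mathcal{K}_v\subset\fb\overline M_k$.
\end{lemma}
\begin{proof}
The trace carries $T_w$ to $q_v$, so the map exists. Let $\mathcal{K}_v$ be the image of $\sum_a(t_{v,a}-1)M_Q$. As $b_{v,i}$ acts by $\sum_aX_{v,a}^i(t_{v,a}-1)$, Cramer's rule for the Vandermonde matrix gives $\delta_v\mathcal{K}_v\subset\fb\overline M_k$.

The fibres of the map from Iwahori to hyperspecial level are products of finite flag varieties. So the kernel of $M_Q^0\to M_\emptyset$ is spanned by differences of delta functions at adjacent flags. Each of these is negated by some $T_w$. Hence twice this kernel lies in $\sum_w(T_w-1)M_Q^0$, which gives the remaining assertion.
\end{proof}

We now let $k$ grow, indexing each $Q_k$ by one fixed set. By (P1) there are a power series ring $\Lambda$ over $\cO$ and surjections $\Lambda\to P_{Q_k}$ which carry the ideal $\fq$ generated by the variables onto $\fq_{Q_k}$. We arrange that distinct fixed variables map to the $s_{v,i}$, the $b_{v,i}$ and the $\delta_v-\delta_v(r_0)$. Passing to a subsequence and renumbering, we may assume that:
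\begin{itemize}
\item the kernels converge $\m_\Lambda$-adically to an ideal $I_\infty$;
\item the maps $\Lambda\to B/\m_B^k$ converge to $\psi:\Lambda/I_\infty\to B$;
\item the maps $\Lambda\to P_\emptyset$ converge to a surjection, through which $\Lambda$ acts on $M_\emptyset$;
\item $\delta_v(r_0)$ is congruent to its limit modulo $p^k$.
\end{itemize}
Thus $\fa$ and $\fb$ may be regarded as ideals of $\Lambda$, and $\delta_v$ as an element of $\Lambda\smallsetminus\fq$. By Proposition \ref{family}(3),
\begin{equation}\label{small}
\psi(\delta_v)\mid p^e,\qquad\psi(\fb)\subset p^{e+2}B.
\end{equation}
Also $x_i\psi$ is the point of $P_\emptyset$ given by $r_i$.

Fix a non-principal ultrafilter. Let $\bM$ and $\bM_\emptyset$ be the ultraproducts of the $\Lambda$-modules $\overline M_k$ and $M_\emptyset/p^k$. Lemma \ref{old} holds for $\bM\to\bM_\emptyset$. Taking limits gives a surjection $\bM_\emptyset\to M_\emptyset$ with $p$-divisible kernel. Let $\widehat P$ be the completed local ring of $\Lambda/I_\infty$ at $\fq$.

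\begin{lemma}\label{faithful}
There are a faithful finite $\widehat P$-module $V$ and a $\Lambda$-linear map $\bM\to V$ whose image in each $V/\fq^jV$ is an $\cO$-lattice.
\end{lemma}
\begin{proof}
Let $\mathcal{S}=\cO[[s_{v,i}]]\subset\Lambda$. The ring $\cO[[t_{v,a}-1]]$ is free over $\mathcal{S}$. So for fixed $j,m$ and large $k$, the module $M_{Q_k}/(\fa^j,p^m)$ is free over $\mathcal{S}/(\fa^j,p^m)$. By (H2), the $T_w$ define an action of $S_n^q$ on it. Take the ultraproduct over $k$ and then the inverse limit over $m$. The result $D_j$ is the $p$-adic completion of a free $\mathcal{S}/\fa^j$-module, and $D_{j+1}/\fa^j=D_j$.

The Banach space $V_j=D_j[1/p]^{S_n^q}$ is a direct summand of $D_j[1/p]$, so it is flat over $\mathcal{S}[1/p]/\fa^j$. Averaging over $S_n^q$ gives compatible maps $\bM\to V_j$, whose images are bounded and span dense subspaces.

The trace gives a surjection $V_j\to M_\emptyset[1/p]$. By the proof of Lemma \ref{old}, $\delta=\prod_v\delta_v$ carries its kernel into the closure of $\fb V_j$. By (H1), $\fb$ acts nilpotently on $V_j$. As $M_\emptyset[1/p]$ is a semisimple Hecke module, some $\beta\in\Lambda\smallsetminus\fq$ has $\beta\fq M_\emptyset=0$. So $\delta\beta\fq$ acts nilpotently on $V_j$. The ideals $(\delta\beta)$ and $\fq$ of $\Lambda[1/p]$ are comaximal. Hence $V_j=V_j'\oplus V_j''$, with $\fq$ nilpotent on $V_j'$ and $\delta\beta$ nilpotent on $V_j''$.

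The quotient of $V_j'$ by the closure of $\fb V_j'$ is the $r_0$-eigenspace of $M_\emptyset[1/p]$, which is nonzero and finite-dimensional. By nilpotence $V_j'$ has a dense finite-dimensional subspace, so it is finite-dimensional. Being flat, it is free over $\mathcal{S}[1/p]/\fa^j$. Thus $V=\varprojlim V_j'$ is nonzero and finite free over $E[[s_{v,i}]]$.

The ideal $I_\infty$ kills $\bM/\m_\Lambda^a\bM$ for all $a$. It therefore kills the image of $\bM$ in $V_j'$, which is a lattice. So $V$ is a finite $\widehat P$-module with support of dimension $nq$. By Lemma \ref{tangent}, $\widehat P$ has embedding dimension at most $nq$. It follows that $\widehat P$ is a regular domain of dimension $nq$, and that $V$ is faithful.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unitary}]
Put $\bN=\bM\otimes_{\Lambda,\psi}B$. By Lemma \ref{old} and (\ref{small}), $p^{e+1}$ carries the kernel of $\bN\to\bM_\emptyset\otimes_\Lambda B$ into $p^{e+2}\bN$. As $\bM_\emptyset/p$ is finite, there is a finitely generated submodule $\bN'$ with
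$$p^{e+1}\bN\subset\bN'+p^{e+2}\bN.$$
Let $\overline{\bN}=\bN/\bigcap_j\m_B^j\bN$. The image of $\bN'$ in it is compact, hence closed. Iterating the inclusion shows that this image contains $p^{e+1}\overline{\bN}$. So $p^{e+1}\overline{\bN}$ is a finite $B$-module.

It is also faithful. Indeed, let $\fp=\ker x_0$, and let $\widehat B$ be the completed local ring at $\fp$. Suppose that $b\in B$ kills $\overline{\bN}$. Then it kills every finitely generated quotient of $\bN$. By Lemma \ref{faithful} it kills $V\otimes_{\widehat P}\widehat B/\fp^j$ for all $j$, and so it kills $V\otimes_{\widehat P}\widehat B$. This module has full support, so $b$ is nilpotent in $\widehat B$. Since $B$ is a domain, $b=0$.

Specialising $p^{e+1}\overline{\bN}$ at $x_1$, we obtain a nonzero $\Lambda$-linear map $\bM\to\cO$, where $\Lambda$ acts on $\cO$ through $x_1\psi$. Now $x_1\psi$ kills $\fb$ but none of the $\delta_v$. By Lemma \ref{old} the map factors through $\bM_\emptyset$, and hence through $M_\emptyset$. So $r_1$ is attached to an automorphic representation of $G$. As $r_1$ is irreducible, the base change of this representation to $\GL_n(\mathbb{A}_L)$ is cuspidal \cite{Lab}.
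\end{proof}

\section{Change of weight}
Call a polarised $r:G_L\to\GL_3(\Qpbar)$ \emph{allowable} if it is irreducible on every open subgroup, is de Rham with weights $\{-a_\tau,0,a_\tau\}$ where all $a_\tau>0$, and at each finite place $v$ is of one of two kinds:
\begin{itemize}
\item \emph{special}: the monodromy operator has rank two and, if $v|p$, then $a_\tau=1$ for all $\tau$ above $v$;
\item potentially unramified if $v\nmid p$, and potentially diagonalizable if $v|p$.
\end{itemize}
The determinant of such an $r$ has finite order. So the Zariski closure of its image has identity component $\mathrm{SO}_3$ or $\SL_3$.

\begin{prop}\label{tensor}
Let $r,r'$ be allowable, with the same semisimplified reduction and the same special places. Suppose that $a'_\tau>2a_\tau$ for each $\tau$ above a non-special place. Then $r$ is automorphic if and only if $r'$ is.
\end{prop}
\begin{proof}
After a base change, the places above $p$ split in $L/F$. We may also assume that at each non-special $v|p$, $r$ and $r'$ lie on the same components of crystalline lifting rings as sums of crystalline characters $d_v$ and $d'_v$ respectively.

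Let $F_3/F$ be a cyclic cubic extension, split above $p$ and ramified somewhere, and put $L_3=F_3L$. By \cite[Lemma A.2.5]{BLGGT} there are conjugate self-dual algebraic characters $\chi,\chi'$ of $G_{L_3}$ such that $s=\Ind_{L_3}^L\chi$ and $s'=\Ind_{L_3}^L\chi'$ have the following form above $p$. At non-special $v$, their three characters have the labelled weights of those of $d_v$ and $d'_v$ respectively. At special $v$, their characters have parallel weights $-3,0,3$. Dividing by Teichm\"uller lifts, we make $\chi$ and $\chi'$ trivial modulo $\varpi$. We claim that $(r\otimes s',r'\otimes s)$ is good. Condition (a) is clear.

(b) The ratio of two distinct conjugates of $\chi'$ has opposite nonzero weights at $\tau$ and $\tau c$, so it has infinite order on $G_{L_3(\zeta_{p^\infty})}$. On this group $r$ is irreducible with no nontrivial self-twist. Mackey's criterion now gives irreducibility. Also $s'(g)$ is regular semisimple for a dense set of $g\in G_{L(\zeta_{p^\infty})}$. Multiplying $g$ by commutators from a small open subgroup fixes $s'(g)$, and moves $r(g)$ through a Zariski dense subset of its coset of $\mathrm{SO}_3$ or $\SL_3$. So we can make the tensor product regular semisimple. The same applies to $r'\otimes s$.

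(c) Take $g\in G_{L_3}$ with $\eps(g)$ of infinite order. Then $s$ and $s'$ are trivial on $gcgc$, and $\eps(gcgc)=\eps(g)^2$. The image of $r\oplus r'$ has semisimple Lie algebra. So some power of $gcgc$ has the same image under $r\oplus r'$ as an element of the closed commutator subgroup of $G_{L_3}$. Let $\sigma$ be their quotient.

(d) Any two potentially unramified representations of the same dimension are linked: pass to an extension over which both are unramified and trivial modulo $\varpi$, and interpolate Frobenius linearly. For the same reason, at a non-special $v|p$ the representation $s$ potentially lies on the component of $d_v$, so it is linked to $r$. Likewise $s'$ is linked to $r'$. At all other places $s$ and $s'$ are linked, and it remains to link $r$ and $r'$ at special places.

At a special $v\nmid p$ they become isomorphic. At a special $v|p$, weak admissibility shows that over some finite $K/L_v$ both are upper triangular with diagonal $(\eps,1,\eps^{-1})$. Such a representation is given by cocycles $x,y$ valued in $E(1)$ and a cochain $z$ valued in $E(2)$ with $dz=-x\cup y$. It is automatically semistable. Given two such triples, we use $H^2(K,E(2))=0$ to choose $w$ with $dw=-x_0\cup y_1-x_1\cup y_0$. Interpolate $x$ and $y$ linearly in $t$, and put
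$$z_t=(1-t)^2z_0+t(1-t)w+t^2z_1.$$
Replacing $t$ by $t/\varpi$ and conjugating by a diagonal matrix gives a linking family over $\cO[[t]]$. This proves the claim.

Both tensor products have distinct weights. By cyclic automorphic induction and \cite[Lemma 4.2.1]{BLGGT}, $r\otimes s'=\Ind(r\otimes\chi')$ is automorphic if and only if $r$ is, and similarly for $r'$. Now apply Theorem \ref{unitary} with $n=9$.
\end{proof}

\begin{prop}\label{seed}
Let $r$ be allowable, let $\Sigma$ be its set of special places, and let $T$ be the union of $\Sigma$ and the places above $p$. Suppose that $r$ has the same semisimplified reduction as some $r_\pi$ with weights $\{-1,0,1\}$, where $\pi_v$ is a twist of Steinberg for all $v\in T$. Then $r$ is automorphic.
\end{prop}
\begin{proof}
Let $p^a$ bound the orders of the $p$-power roots of unity of degree at most $3$ over $L$. This bound survives a base change disjoint from $L(\zeta_{p^\infty})$. After one, we may assume that $L/F$ is unramified, that $T$ is split, and that $\pi$ has Iwahori-fixed vectors everywhere. We may also assume that $\pi$ is unramified outside $T\sqcup\Xi$, where $\Xi$ is a nonempty set of split places with $q_u\equiv1\bmod p^{a+2}$.

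For $T'\subset T$, let $G_{T'}$ be the definite unitary group in three variables which is the unit group of a division algebra at $T'$ and is quasi-split at the other finite places (see \cite[\S3.3]{CHT} and \cite{Lab}). We use maximal compact level at $T'$, Iwahori level at the other places of $T\cup\Xi$, and hyperspecial level elsewhere.

The representation $\pi$ comes from $G_T$. For $u\in\Xi$ choose three distinct characters of $k_u^\times$ of order dividing $p^2$. Together these give a character $\xi$ of the level. It is trivial modulo $\varpi$, and by the choice of $a$ it is trivial on all arithmetic stabilisers. So every form modulo $\varpi$ lifts to a form of type $\xi$, and there is an eigenform of type $\xi$ congruent to $\pi$. Its type prevents it from being one-dimensional, so its base change $\pi_1$ is cuspidal. Moreover $\pi_1$ is a twist of Steinberg at $T$, and $r_{\pi_1}$ is potentially unramified elsewhere. On every open subgroup $r_{\pi_1}$ is both semisimple and indecomposable, hence irreducible.

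Now transfer $\pi_1$ to $G_\Sigma$. It is ordinary at $T\smallsetminus\Sigma$, being Steinberg of weight zero there. Let $H\subset G_{L,T\cup\Xi}$ be the intersection of the subgroups of index at most $3$. Choose $h_1,\dots,h_9\in H$ whose images under $r_{\pi_1}$ are linearly independent. Then $\theta=\det(\operatorname{tr}(h_ih_j))$ defines a Hecke operator on the localised forms of every weight, and $\theta(\pi_1)\neq0$.

Let $\lambda$ be the weight which is $(b,0,-b)$ above $T\smallsetminus\Sigma$ and zero above $\Sigma$. Here $b$ is large and divisible by the exponent of $(\cO_L/p^m)^\times$. By the independence of weight in Hida theory (cf.\ \cite[\S2]{Ger}), the modules of ordinary forms of type $\xi$ with coefficients modulo $p^m$ in weights $0$ and $\lambda$ are isomorphic. The cokernel of reduction modulo $p^m$ is killed by the product of the orders of the stabilisers, which is independent of $m$ and $\lambda$. So for large $m$ there is an ordinary eigenform of weight $\lambda$ and type $\xi$, congruent to $\pi$, on which $\theta\neq0$.

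Its Galois representation $r'$ is irreducible on $H$. Having distinct weights, it is then irreducible on every open subgroup by Clifford theory, and it is automorphic. It is special at $\Sigma$ and potentially unramified outside $T$. At $T\smallsetminus\Sigma$ it is ordinary with weights $\{-b-1,0,b+1\}$. It is therefore potentially crystalline there, and potentially diagonalizable by \cite[Lemma 1.4.3]{BLGGT}. Apply Proposition \ref{tensor}.
\end{proof}

\section{Modularity lifting theorems}\label{final}
Let $\rho$ be as in the introduction, satisfying (1). If $\rho$ is reducible on an open subgroup, then it is induced from an algebraic Hecke character of a quadratic extension. The weights are distinct, so this extension is CM and $\rho$ is modular. We assume from now on that $\rho$ is irreducible on every open subgroup.

Then $\ad^0\rho$ is allowable over every CM field containing $F$. The only point to check is that potentially Barsotti--Tate representations are potentially diagonalizable. For $p>2$ this is \cite[Lemma 4.4.1]{GK}, and the argument works for all $p$, as follows. The ordinary case is \cite[Lemma 1.4.3]{BLGGT}. Over a large local field, the non-ordinary Barsotti--Tate lifts of the trivial representation with given determinant form a single component, by \cite{Kis}, \cite[Proposition 2.3]{Gee} and, for $p=2$, \cite[\S2.3]{Kis2}. This component contains a twist of the Tate module of a supersingular CM elliptic curve, which is potentially diagonal.

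Let $T$ consist of the places of $F$ above $p$ and those at which $\rho$ has nonzero monodromy.

\begin{thm}\label{potential}
The representation $\rho$ becomes modular over a finite totally real extension. In particular, it is totally odd.
\end{thm}
\begin{proof}
By Proposition \ref{seed} and Lemma \ref{descend} below, it is enough to find a $\pi$ as in that proposition over some CM field. We adapt the argument of \cite{Qian} to a real parameter.

As in Lemma \ref{lattice}, the orthogonal representation $\ad^0\rho$ has a self-dual lattice. So for some finite field $\F$ it has a reduction $\rbar_p$ with values in $\{g\in\SL_3(\F):{}^tgg=1\}$. By \cite[\S2]{Qian} there is an odd $N>400$, prime to $3$ and to $T$, such that $\F\subset\F_p(\zeta_N)$ and $-1$ is not a power of $p$ modulo $N$. Replace $F$ by $F\Q(\zeta_N)^+$, and put $L=F(\zeta_N)$.

Choose a non-CM elliptic curve $Y/\Q$ whose mod $3$ image over $F$ is $\GL_2(\F_3)$. Choose a large prime $l\equiv1\bmod N$ of good ordinary reduction, such that the mod $l$ image over $L$ is $\GL_2(\F_l)$. Put $\rbar_l=\ad^0Y[l]$, again written in an orthonormal basis for a multiple of the trace form.

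Let $\lambda|p$ and $\lambda'|l$ be places of $\Q(\zeta_N)$. We use the following from \cite[\S\S3--4]{Qian}, with $n=3$. An eigenspace in the middle cohomology of $\sum_iX_i^N=Nt\prod_iX_i$ gives rank three lisse sheaves $V_\lambda,V_{\lambda'}$ on $Z=\mathbb{A}^1\smallsetminus\mu_N$ over $\Q(\zeta_N)$, with these properties.
\begin{itemize}
\item Their fibres are compatible, and are de Rham with three consecutive weights.
\item The geometric monodromy has determinant one, and at $\infty$ it is regular unipotent. Modulo $\lambda\lambda'$ its image is $\mathcal{H}=\SL_3(k(\lambda))\times\SL_3(\F_l)$.
\item $V_{\lambda',t}$ is ordinary if $t$ is $l$-adically close to $0$.
\end{itemize}
Complex conjugation inverts the character defining the eigenspace, so Poincar\'e duality gives $V_\lambda^c\cong V_\lambda^\vee\otimes\eps^{2-N}$.

At the rational tangential base point at $\infty$, the monodromy filtration has graded pieces $\eta_\lambda\eps,\eta_\lambda,\eta_\lambda\eps^{-1}$ for some character $\eta_\lambda$. The sheaf $W_\lambda=V_\lambda\otimes\eta_\lambda^{-1}$ has trivial determinant and weights $\{-1,0,1\}$. Comparing graded pieces shows that $W_\lambda^c\cong W_\lambda^\vee$. The same holds for $\lambda'$. The characters $\eta_\lambda$ and $\eta_{\lambda'}$ come from algebraic Hecke characters with the same cube. So $W_{\lambda,t}$ and $W_{\lambda',t}$ are compatible up to a twist of finite order.

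The reductions of these sheaves are absolutely irreducible of odd rank, so their pairings are symmetric. By scaling the pairings and changing bases, we make the Gram matrices have determinant one. We obtain a homomorphism $\pi_1(Z_F)\to\mathcal{H}\rtimes\{1,\jmath\}$. A second one is given by $g\mapsto(\rbar_p,\rbar_l)(g)\jmath^{i}$, where $i=0$ if $g$ fixes $L$ and $i=1$ otherwise. Their isomorphisms form an $\mathcal{H}$-torsor $\widetilde Z\to Z_F$, which is geometrically connected by the description of the monodromy.

The curve $\widetilde Z$ has points at every real place. Indeed, over any finite field, two symmetric $3\times3$ matrices of determinant one are congruent under $\SL_3$. This includes characteristic $2$, where such a matrix cannot be alternating.

Moret-Bailly's theorem \cite[Proposition 3.1.1]{BLGGT} now gives a point of $\widetilde Z$ over a totally real $F'$ disjoint from $L(Y[3l])$. We can arrange that its image $t$ has negative valuation above $T$, and is close to $0$ above $l$. The curve $Y$ is modular over $F'$ because of its mod $3$ image \cite[Theorem 3]{FLS}. So $\rbar_l$ has an ordinary automorphic lift over $F'L$, and $W_{\lambda',t}$ is automorphic by the ordinary lifting theorem \cite[Theorem 2.4.1]{BLGGT}.

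Above $T$, inertia acts on $W_{\lambda',t}$ through the monodromy at $\infty$ (up to a twist), so the automorphic representation is a twist of Steinberg there. Thus $W_{\lambda,t}=r_\pi$ for a $\pi$ of the required kind.
\end{proof}

\begin{thm}
If $\rhobar$ is modular or has solvable image, then $\rho$ is modular.
\end{thm}
\begin{proof}
By Theorem \ref{potential}, $\rhobar$ is totally odd. After base changes, Lemma \ref{steinberg} below gives a form $f$. Let $\pi$ be the base change of the Gelbart--Jacquet lift of $f$ to a quadratic CM extension. Apply Proposition \ref{seed} to $\ad^0\rho$ and $\pi$, then Lemma \ref{descend}, and then solvable descent.
\end{proof}

\begin{lemma}\label{descend}
Let $F'/F$ be totally real, and let $L/F'$ be a quadratic CM extension. If $\ad^0\rho|_{G_L}$ is automorphic, then $\rho|_{G_{F'}}$ is modular.
\end{lemma}
\begin{proof}
By \cite[Lemma 1.5]{BLGHT}, $\ad^0\rho|_{G_{F'}}$ comes from a regular algebraic cuspidal representation $\Pi$ of $\GL_3(\mathbb{A}_{F'})$. It is self-dual with trivial central character, so by \cite{Ram} it is the adjoint lift of a cuspidal representation $\pi_2$ of $\GL_2(\mathbb{A}_{F'})$. The archimedean parameters of $\Pi$ show that $\pi_2$ is a twist of a discrete series of weight $a_\tau+1$ at each real place $\tau$. These weights have the same parity, because $\det\rho$ has parallel weight. So a twist of $\pi_2$ is a Hilbert modular form.

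Its Galois representation has the same adjoint as $\rho|_{G_{F'}}$, so the two differ by a character. That character is de Rham, hence a power of $\eps$ times a character of finite order.
\end{proof}

\begin{lemma}\label{steinberg}
Suppose that $\rhobar$ is totally odd, and is modular or has solvable image. After a sequence of base changes there is a cusp form $f$ of parallel weight two which is a twist of Steinberg at every place above $T$, and such that $\rhobar_f$ is a twist of $\rhobar$.
\end{lemma}
\begin{proof}
Suppose first that $\rhobar$ becomes reducible after some sequence of base changes. By oddness we may then assume that it is a twist of $1\oplus\overline\eps$. We may also assume that $[F:\Q]$ and $|T|$ are even. Let $D$ be the definite quaternion algebra ramified exactly at $T$ among the finite places.

Choose $u\notin T$ with $q_u\equiv1$ modulo a high power of $p$, and a character $\xi$ of $k_u^\times$ of order $p^2$. The character $\xi(a/d)$ of the Iwahori subgroup at $u$ is trivial on the arithmetic stabilisers for $D^\times/F^\times$. So the constant function modulo $\varpi$ lifts to a form of this type, and there is an eigenform of this type congruent to it. This is not one-dimensional, and we take $f$ to be its Jacquet--Langlands transfer.

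Now suppose that $\rhobar$ stays irreducible. We may assume that $\det\rhobar=\overline\eps^{-1}$, that $\rhobar$ is unramified outside $p$, and that $\rhobar$ is trivial at each place of $T$. We first find an ordinary modular lift. Any weight will do, since Hida theory \cite{Wil} then gives one of weight two.

If the image is solvable, then $\rhobar$ lifts to a totally odd Artin representation with solvable image. (For $p=2$ it is dihedral, and we fix the signs by twisting the inducing character by a quadratic one.) By Langlands--Tunnell this comes from a form of weight one. After a base change that form is unramified above $p$, hence ordinary. If $p=5$ and $\rhobar$ is exceptional in the sense of \cite{KT}, an ordinary modular lift is constructed in that paper.

In the remaining cases, \cite[Theorem 1.1.1]{EGPZ} gives lifts of $\rhobar$, unramified outside $p$ and with prescribed totally odd determinant, on any prescribed components of regular potentially semistable lifting rings. Take one lift $\rho_1$ which is Barsotti--Tate and nowhere ordinary. Take another lift $\rho_2$ which lies at each $v|p$ on the ordinary crystalline component through $1\oplus\eps^{-b}$, where $b>2$ and $b\equiv1\bmod2(p-1)$. The lift $\rho_1$ is modular, by \cite[Theorem 1.1]{KT} if $p>2$ and by \cite[Theorem 3.3.5]{Kis2} if $p=2$. (The extra hypothesis of the latter concerns only potentially ordinary places.) By Proposition \ref{tensor} and Lemma \ref{descend}, $\rho_2$ is modular.

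After a further base change, $[F:\Q]$ is even and we have an ordinary form of weight two lifting $\rhobar$, with trivial central character and Iwahori-fixed vectors at $T$. We raise its level by Ribet's method, one place at a time, as in \cite[\S3.5]{Kis}. Work at a neat level on the definite quaternion algebra ramified at the places already treated, which we suppose even in number. Let $v\in T$ be the next place. Localise at the maximal ideal of our form, including the operators $U_w$ for the other places $w|p$.

Suppose that no form in this localisation is Steinberg at $v$. The degeneracy map from two copies of level prime to $v$ to Iwahori level at $v$ is injective modulo $\varpi$, by strong approximation and the irreducibility of $\rhobar$. Dually, the trace map in the other direction is onto. The ranks agree, so both maps are isomorphisms. But their composite has determinant $(q_v+1)^2-T_v^2$. This lies in the maximal ideal, because $\rhobar$ is trivial at $v$ and, if $v|p$, the form is ordinary. This is a contradiction.

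So there is a congruent ordinary form which is also a twist of Steinberg at $v$. Pass to a real quadratic extension in which the treated places split and the untreated ones are inert, and repeat.
\end{proof}

\end{document}
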